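\documentclass[reqno]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm, amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ap}[1]{\langle #1\rangle_P}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Hydrodynamics without attractiveness for infinite-mean jumps]{Hydrodynamic limits without attractiveness for asymmetric particle systems with infinite-mean jumps}
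\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric misanthrope processes on $\Z^n$ considered by Sethuraman and Shahar, with jump rates of order $\|d\|^{-(n+\alpha)}$, in the range $0<\alpha\leq 1$ where jumps have no mean. At the critical value $\alpha=1$, we show that the density converges, in time scale $N/\log N$, to the entropy solution of a Burgers-type equation. This holds beyond shocks and in every dimension, without attractiveness and without convexity of the flux, provided the occupation numbers are bounded or the departure rate grows linearly. When $0<\alpha<1$, with no further assumption, we show that the nonlocal hydrodynamic equation has a unique solution of finite energy, and that the full sequence of empirical measures converges to it.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the large-scale evolution of mass in asymmetric conservative particle systems with heavy-tailed jumps. For asymmetric systems, the central difficulty is to decide which weak solution of the macroscopic equation the particles follow. In the finite-range setting, Rezakhanlou \cite{Rez} showed that they follow the entropy solution of Kru\v{z}kov \cite{Kruz}. His proof couples two copies of the process, and needs the monotonicity of the rates known as `attractiveness'. The relative entropy method \cite{Yau}, \cite[Chapter 6]{KL} needs no monotonicity, but stops at the first shock. Stochastic compensated compactness \cite{FT} goes beyond shocks in one dimension, after an accelerated symmetric noise is added to the dynamics.

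Long jumps were treated by Jara \cite{Jara} in the symmetric case, and by Sethuraman and Shahar \cite{SS} in the asymmetric case. In \cite{SS}, a particle moves from $x$ to $x+d$ at rate $p(d)g(\eta(x))h(\eta(x+d))$, where $\eta(x)$ is the occupation number at $x$ and
\begin{equation}\label{p}
p(d)=\frac{\one(d>0)}{\|d\|^{n+\alpha}}.
\end{equation}
Here, $d>0$ stands for $d\in[0,\infty)^n\setminus\{0\}$. For $\alpha<1$, it is proved in \cite{SS} that limit points of the empirical density are weak solutions of a nonlocal equation. Uniqueness, and hence convergence, is left open, and is recorded again as open by Gon\c{c}alves, Kern and Xu \cite{GKX}. For $\alpha>1$, and in a remark for $\alpha=1$, the entropy solution of a scalar conservation law is derived in \cite{SS}, for attractive systems only.

Our results are the following. When $\alpha=1$ (Theorem \ref{main1}), we derive the entropy solution without attractiveness, for all the models of \cite{SS} with bounded occupation numbers, and for zero-range models with $g(k)\geq c_0k$. The dimension and the shape of the flux are arbitrary, and the dynamics is not modified. When $\alpha<1$ (Theorems \ref{unique} and \ref{main0}), under exactly the assumptions of \cite{SS}, we identify a class in which weak solutions are unique, and obtain the full hydrodynamic limit. Non-attractive systems with $\alpha>1$ are not covered; see Subsection \ref{remarks}.

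The starting point is that the \emph{averaged} jump rate in these models is always monotone, even when $g$ and $h$ are not. One may therefore try to treat the coarse-grained system as a monotone difference scheme, in the manner of Crandall and Majda \cite{CM}. When $\alpha<1$, this can be done after passing to the limit, with the help of an energy estimate.

When $\alpha=1$, it must be done in the particle system. Each dyadic range of jump lengths now carries the same share of the current. This allows us to find a block size $\ell=N^{o(1)}$ at which the cost of replacing rates by their averages is negligible. However, such blocks are too noisy: the It\^o correction for a convex function of the block density diverges. The main new step is to construct an entropy which ignores small oscillations on all scales, so that its It\^o correction is confined to a sparse set of interfaces. It is defined through ground states of an Ising model on a dyadic tree. The construction is modeled on the level set description of total variation denoising \cite{Cham}, and on the averaging over grid translates in \cite{CD}. The leading error which it creates has a sign, by convexity.

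The article is arranged as follows. Sections \ref{models} and \ref{results} give the models and the results, and Section \ref{prelim} the basic estimates. Sections \ref{outline0} and \ref{uniq_sect} treat $\alpha<1$. In Section \ref{outline1}, we deduce the result for $\alpha=1$ from a microscopic entropy inequality. That inequality is proved in Section \ref{ent_sect}, using the block estimates of Section \ref{blocks} and the entropy built in Section \ref{tree}. Sections \ref{outline1}--\ref{ent_sect} do not depend on Sections \ref{outline0} and \ref{uniq_sect}.

\section{Models}\label{models}

We work in the setting of \cite[Section 2]{SS}. Let $M_0\in\{1,2,\ldots,\infty\}$ be the maximal occupation number, and let $\I=[0,M_0]\cap\R$. With $p$ as in \eqref{p}, and $\delta_x$ the configuration with one particle at $x$, the generator is
$$Lf(\eta)=\sum_{x,d\in\Z^n}p(d)\,g(\eta(x))\,h(\eta(x+d))\big(f(\eta-\delta_x+\delta_{x+d})-f(\eta)\big).$$
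The function $g$ is $\kappa$-Lipschitz, vanishes at $0$, and is positive elsewhere. The function $h$ is bounded, positive below $M_0$, and vanishes at $M_0$ when $M_0<\infty$. For the construction of the process, $g(i)h(j)$ is taken to be Lipschitz in $(i,j)$. We normalize $h(0)=1$. We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the maximum norm, and use \eqref{p} also for arguments in $\R^n$.

\subsection{Invariant measures and averaged rates}
As in \cite{SS}, we assume that
\begin{equation}\label{grad}
g(i)h(j)-g(j)h(i)=g(i)-g(j)
\end{equation}
for all admissible $i,j$, and that the weights $\lambda^k\prod_{j=1}^k h(j-1)/g(j)$ are summable in $k$ for every $\lambda\geq0$. The latter is the exponential moment condition `FEM' of \cite{SS}. Let $\Theta_\rho$ be the probability measure proportional to these weights, with $\lambda=\lambda(\rho)$ chosen so that its mean is $\rho$. When $M_0<\infty$, let $\Theta_{M_0}$ be the point mass at $M_0$. The product measures $\nu_\rho$ with marginals $\Theta_\rho$ are invariant. Put
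$$\Phi(\rho)=E_{\Theta_\rho}[g],\qquad \Psi(\rho)=E_{\Theta_\rho}[h],\qquad F(a,b)=\Phi(a)\Psi(b).$$

Taking $j=1$ in \eqref{grad} gives $h=1-cg$ for a constant $c$. We have $c\geq0$: otherwise $M_0=\infty$, $g$ is bounded and $h\geq1$, contrary to FEM. Since $\Phi=\lambda\Psi$,
$$\Psi=1-c\Phi,\qquad \Phi=\frac{\lambda}{1+c\lambda},\qquad \Phi'(\rho)=\frac{{\rm Cov}_{\nu_\rho}(g(\eta(0)),\eta(0))}{{\rm Var}_{\nu_\rho}(\eta(0))}\leq\kappa .$$
The function $\Phi$ is smooth with $\Phi'>0$ on all of $\I$; at the endpoints, expand $\rho$ and $\Phi$ in $\lambda$ or $1/\lambda$. Hence, $F$ is Lipschitz, $0\leq F(a,b)\leq\kappa a$, and \emph{$F$ is nondecreasing in $a$ and nonincreasing in $b$}.

We will use this monotonicity as in \cite{CM}. For a triple $\mathbf a=(a_-,a_0,a_+)\in\I^3$, let $\cJ(\mathbf a)=F(a_-,a_0)-F(a_0,a_+)$, which is nondecreasing in $a_-$ and $a_+$. If $\sigma\in[0,1]$ equals $1$ when $a_0>b_0$ and $0$ when $a_0<b_0$, then
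\begin{equation}\label{CM}
\sigma\big(\cJ(\mathbf a)-\cJ(\mathbf b)\big)\leq\min\big\{\cJ(\mathbf a\vee\mathbf b)-\cJ(\mathbf b),\ \cJ(\mathbf a)-\cJ(\mathbf a\wedge\mathbf b)\big\}.
\end{equation}
The same holds if $F$ is truncated from above by a constant.

\subsection{Initial and empirical measures}
Let $\rho_0:\R^n\to[0,M_0)$ be continuous, and equal to $\rho^*\in(0,M_0)$ off a compact set. The process starts from the product measure $\mu^N$ with marginals $\Theta_{\rho_0(x/N)}$. Let $\eta_t$ be the process generated by $\gamma_NL$, where
$$\gamma_N=N^\alpha\ \text{ if }\alpha<1,\qquad \gamma_N=N/\log N\ \text{ if }\alpha=1,$$
and let $E^N$ be the associated expectation. For fixed $T$, denote by $P^N$ the law of
$$\pi^N_t=\frac1{N^n}\sum_x\eta_t(x)\delta_{x/N},\qquad 0\leq t\leq T,$$
on the Skorohod space of paths of Radon measures, with the vague topology.

\subsection{Additional assumption when $\alpha=1$}
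Only when $\alpha=1$, we suppose that for some $c_0>0$,
\begin{equation}\label{LG}
g(k)\geq c_0k\quad\text{for all admissible }k.
\end{equation}
This is automatic if $M_0<\infty$. If $M_0=\infty$, it forces $h\equiv1$. No monotonicity of $g$ or $h$ is assumed anywhere.

\section{Results}\label{results}

Test functions $G$ are smooth with compact support in $[0,T)\times\R^n$, and $\iint$ denotes integration over $[0,T]\times\R^n$.

Suppose first that $\alpha<1$, and let $\vartheta(u)=(1+\|u\|^2)^{-(n+\alpha)/2}$. A measurable $\rho:[0,T]\times\R^n\to\I$ with $\iint\rho\vartheta<\infty$ is a \emph{weak solution}, with $\I$-valued initial datum $\rho_0\in L^1(\vartheta\,du)$, if for all test functions
\begin{equation}\label{weak}
\int\rho_0G_0+\iint\rho\,\partial_tG+\iint\!\!\int p(v)F\big(\rho_t(u),\rho_t(u+v)\big)\big(G_t(u+v)-G_t(u)\big)\,dv\,du\,dt=0.
\end{equation}
It is an \emph{energy solution} if, in addition, $\sqrt{1+\Phi(\rho)}\in L^2(0,T;H^{\alpha/2}_{loc}(\R^n))$. We do not assume that $\rho$ is bounded.

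\begin{thm}\label{unique}
Let $\alpha<1$. Any two energy solutions $\rho,\rho'$ satisfy, for a.e. $t$,
$$\int(\rho_t-\rho'_t)_+\,\vartheta\,du\leq e^{Ct}\int(\rho_0-\rho'_0)_+\,\vartheta\,du,$$
where $C=C(n,\alpha,\kappa)$. In particular, an energy solution is determined by its initial datum.
\end{thm}

\begin{thm}\label{main0}
Let $\alpha<1$. There is a unique energy solution $\rho$ with initial datum $\rho_0$. It satisfies $\inf\rho_0\leq\rho\leq\sup\rho_0$, and $P^N$ converges weakly to the point mass on the path $\rho(t,u)du$.
\end{thm}

We now turn to $\alpha=1$. With $d\theta$ the surface measure on the unit sphere, let
$$\mathbf m=\lim_{R\uparrow\infty}\frac1{\log R}\sum_{|d|\leq R}d\,p(d)=\int_{\|\theta\|=1,\ \theta>0}\theta\,d\theta .$$
When $n=1$, $\mathbf m=1$.

\begin{thm}\label{main1}
Let $\alpha=1$ and $n\geq 1$, and assume \eqref{LG}. Then $P^N$ converges weakly to the point mass on the path $\rho(t,u)du$, where $\rho$ is the Kru\v{z}kov entropy solution of
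\begin{equation}\label{burgers}
\partial_t\rho+\mathbf m\cdot\nabla\big[\Phi\Psi(\rho)\big]=0,\qquad\rho(0,\cdot)=\rho_0.
\end{equation}
\end{thm}

\subsection{Remarks}\label{remarks}\mbox{}

{\bf 1.} {\it An example.} Take $h\equiv1$, $g(2)=4$, and $g(k)=k$ otherwise. This process is not attractive. Here $\Phi(\rho)-\rho=\lambda^2/(e^\lambda+1+\lambda)$ with $\lambda=\lambda(\rho)$, so the flux is neither convex nor concave. For such fluxes, the thermodynamic entropy inequality alone does not in general select a solution, and the proof has to produce all of Kru\v{z}kov's inequalities.

\vskip .1cm
{\bf 2.} {\it Related uniqueness results.} Theorem \ref{unique} answers the question in \cite[Subsection 3.1, Remark 1]{SS}. An energy condition was used for uniqueness in the symmetric zero-range case in \cite{Jara}. For one-dimensional equations of the type \eqref{weak} with compactly supported kernels, uniqueness of bounded entropy solutions is proved in \cite{DHL}. In Theorem \ref{unique}, entropy inequalities are not assumed, and most of the proof consists in deriving them.

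\vskip .1cm
{\bf 3.} {\it What is not proved.} We do not remove attractiveness when $\alpha>1$. The factor $\log\ell$ in \eqref{scale} below then becomes $\ell^{\alpha-1}$, and no suitable block size need exist. We also do not know whether \eqref{LG} can be dropped for unbounded occupation numbers when $\alpha=1$, or whether the energy condition can be dropped in Theorem \ref{unique}.

\section{Preliminaries}\label{prelim}

Constants $C$ may change from line to line, and do not depend on $N$. Let $(\tau_z\eta)(x)=\eta(x+z)$ and $\tau_zX(\eta)=X(\tau_z\eta)$. For a function $X\geq0$ of the configuration, put
$$\av X=\sup_{y\in\Z^n}\frac1{N^n}\sum_{|z-y|\leq N}\int_0^TE^N\big[\tau_zX(\eta_t)\big]\,dt.$$
This quantity is translation invariant and subadditive, and satisfies the Schwarz inequality.

\subsection{Entropy and Dirichlet forms}
Write $\nu=\nu_{\rho^*}$ and $\lambda^*=\lambda(\rho^*)$. For a probability density $f$ with respect to $\nu$, and $x\neq y$, a change of variables gives
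\begin{equation}\label{cov}
E_f\big[g(\eta(x))h(\eta(y))X(\eta-\delta_x)\big]=\lambda^*\int h(\zeta(x))h(\zeta(y))X(\zeta)f(\zeta+\delta_x)\,\nu(d\zeta).
\end{equation}
Accordingly, the Dirichlet form of a bond with unit rate is
$$I_{x,y}(f)=\lambda^*\int h(\zeta(x))h(\zeta(y))\Big(\sqrt{f(\zeta+\delta_x)}-\sqrt{f(\zeta+\delta_y)}\Big)^2\nu(d\zeta).$$
Let $f_t$ be the density of the law of $\eta_t$. The relative entropy of $\mu^N$ with respect to $\nu$ is $O(N^n)$. Hence, the entropy production inequality of \cite[Subsection 4.1]{SS} gives
\begin{equation}\label{ent}
\int f_t\log f_t\,d\nu\leq CN^n,\qquad \int_0^T\sum_{x,d}p(d)I_{x,x+d}(f_t)\,dt\leq\frac{CN^n}{\gamma_N}.
\end{equation}

Suppose $0\leq b_x\leq1$ and $\sum_xb_x\leq C_1N^n$. By the entropy inequality, for every $\gamma>0$,
\begin{equation}\label{UI}
\frac1{N^n}\sum_xb_xE^N\big[\eta_t(x)\one(\eta_t(x)>K)\big]\leq\frac C\gamma+\frac{C_1}\gamma\log E_\nu\big[e^{\gamma\eta(0)\one(\eta(0)>K)}\big].
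\end{equation}
By FEM, the left side is bounded, and vanishes as $K\uparrow\infty$ uniformly in $N$, $t$ and $b$. In particular, $\av{\eta(0)}\leq C$, and block averages of $\eta$ are uniformly integrable with respect to $\av{\cdot}$.

\subsection{A reservoir estimate}
All our replacement estimates come from the next lemma, in which one set of sites serves as a reservoir for another. Let $\Lambda,\Lambda'$ be disjoint finite sets, each with at least $m$ sites, and let $\Av$ be the average over $x\in\Lambda$ and $y\in\Lambda'$. Given local functions $w=(w_x)_{x\in\Lambda}$, define
\begin{align*}
M&=1+\Av\big[g(\eta(x))+g(\eta(y))\big],\\
U_w&=\Av\big[g(\eta(x))h(\eta(y))w_x(\eta-\delta_x)-g(\eta(y))h(\eta(x))w_x(\eta-\delta_y)\big].
\end{align*}

\begin{lem}\label{res}
Suppose $|w_x|\leq K$. Let $U$ be a local function such that $|U-U_w|\leq KM/m$, and $|U(\eta)-U(\eta-\delta_z)|\leq KM(\eta)/m$ whenever $\eta(z)\geq1$. There is $C=C(K,\kappa)$ such that, for $m\geq C$ and every density $f$ with $E_f[M]<\infty$,
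$$E_f\Big[\frac{U^2}M\one\big(|U|>m^{-1/4}M\big)\Big]\leq C\Av I_{x,y}(f)+Ce^{-m^{1/4}/4}E_f[M].$$
\end{lem}

\begin{proof}
Let $\epsilon=m^{-1/4}$, $\theta=m^{-1/2}$ and $v=U/M$. Then $|v|\leq2K$, and the removal of a particle changes $v$ by at most $C/m$. Put
$$H=\theta\log\big(1+e^{(v-\epsilon/2)/\theta}\big).$$
As $0\leq\partial_v\log H\leq1/\theta$, we have $H(\eta-\delta_z)=(1+O(\theta))H(\eta)$. Therefore,
$$U_{wH}\geq MH(v-C\theta)\geq MH^2-Ce^{-m^{1/4}/4}M.$$
For the second inequality, note that $H\leq(v-\epsilon/2)_++\theta\leq v-C\theta$ when $v\geq\epsilon/4$, while $H\leq e^{-\epsilon/(4\theta)}$ when $v<\epsilon/4$. On the other hand, by \eqref{cov} and the Schwarz inequality,
\begin{align*}
E_f[U_{wH}]&=\lambda^*\Av\int h(\zeta(x))h(\zeta(y))\,w_x(\zeta)H(\zeta)\big(f(\zeta+\delta_x)-f(\zeta+\delta_y)\big)\nu(d\zeta)\\
&\leq C\big(\Av I_{x,y}(f)\big)^{1/2}E_f[MH^2]^{1/2}.
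\end{align*}
Thus $E_f[MH^2]$ obeys the stated bound. Since $H\geq v/2$ when $v>\epsilon$, this handles $U>\epsilon M$. For $U<-\epsilon M$, replace $(w,U)$ by $(-w,-U)$.
\end{proof}

\subsection{Tightness}\label{tight}
The argument of \cite[Proposition 4.7]{SS} covers all $\alpha\leq1$, since $\gamma_N\sum_dp(d)\min(1,|d|/N)\leq C$. Indeed, for $G\in C_c^\infty(\R^n)$, the drift of $\langle\pi^N_t,G\rangle$ is bounded by $CN^{-n}\sum_xb_x\eta_t(x)$, with $b$ as in \eqref{UI}. It is therefore at most $CK$ plus a term whose mean vanishes uniformly as $K\uparrow\infty$. The martingale part has variance $O(N^{-n})$. Hence, $\{P^N\}$ is tight, and its limit points are supported on continuous paths.

\section{Proof outline: Hydrodynamic limit when $\alpha<1$}\label{outline0}

We prove Theorem \ref{main0}, given Theorem \ref{unique}. Let $P^*$ be a limit point. By \cite[Theorem 3.1]{SS}, it is supported on paths $\rho(t,u)du$ which satisfy \eqref{weak}. By \eqref{UI} with $b_x=\vartheta(x/N)$, also $\iint\rho\vartheta<\infty$ a.s. We need to verify the energy condition.

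\vskip .2cm
{\it Step 1.} We first show, for $\Lambda=[-\theta N,\theta N]^n\cap\Z^n$, that
\begin{equation}\label{repl}
\lim_{\theta\downarrow0}\limsup_{N\uparrow\infty}\av{\,|\Av_\Lambda g(\eta(x))-\Phi(\Av_\Lambda\eta(x))|\,}=0.
\end{equation}
Take $\Lambda'=\Lambda+\lceil3\theta N\rceil(1,\ldots,1)$, so that $p(y-x)\geq C^{-1}(\theta N)^{-n-\alpha}$. Let $\mu$ be the empirical law of the occupation numbers in $\Lambda$, and let $b=\Av_{\Lambda'}g(\eta(y))$. For $j<M_0$, the choice $w_x=\one(\eta(x)=j)$ gives
$$U_w=U_j:=(1-cb)\,g(j+1)\mu(j+1)-b\,h(j)\mu(j).$$
By Lemma \ref{res}, \eqref{ent} and the Schwarz inequality, $\limsup_N\av{|U_j|}\leq C_j\theta^{\alpha/2}$.

By \eqref{UI}, the space-time averaged laws of $(\mu,b)$ are tight, when $\mu$ is given the norm $\sum_j(1+j)|\mu(j)|$. Their limits, as $N\uparrow\infty$ and then $\theta\downarrow0$, are supported where all $U_j$ vanish. These equations force $\mu=\Theta_a$ for some $a\in\I$, and so $\sum_jg(j)\mu(j)=\Phi(\sum_jj\mu(j))$. Uniform integrability now gives \eqref{repl}.

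\vskip .2cm
{\it Step 2.} Fix $\beta>0$, and now let $\Lambda$ be the box of radius $\beta N$. Let $X^N(t,u)$ be the average of $g(\eta_t(\cdot))$ over $\Lambda+\lfloor Nu\rfloor$, and let $\iota_\beta$ be the uniform density on $[-\beta,\beta]^n$. By \eqref{repl}, $X^N-\Phi(\pi^N*\iota_\theta)*\iota_\beta$ vanishes in mean in $L^1_{loc}$ as $N\uparrow\infty$ and $\theta\downarrow0$. Hence, along the subsequence defining $P^*$, $X^N$ converges in law in $L^1_{loc}$ to $\Phi(\rho)*\iota_\beta$.

Apply Lemma \ref{res} with $w\equiv1$ and $\Lambda'=\Lambda+d$, where all $d_i\geq4\beta N$. Then $p(d)\leq Cp(y-x)$. If $X,X'$ are the averages of $g$ over $\Lambda,\Lambda'$, then $U_w=X-X'$ by \eqref{grad}, and $(\sqrt{1+X}-\sqrt{1+X'})^2\leq U_w^2/M$. Summing over $d$ and over translates, and using \eqref{ent}, we obtain
$$\limsup_{N\uparrow\infty}E^N\int_0^T\!\!\int_{|u|\leq R}\int_{[5\beta,R]^n}p(v)\Big(\sqrt{1+X^N(t,u+v)}-\sqrt{1+X^N(t,u)}\Big)^2dv\,du\,dt\leq C,$$
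with $C$ independent of $R$ and $\beta$. Let $N\uparrow\infty$, $R\uparrow\infty$ and $\beta\downarrow0$. By Fatou's lemma, $s=\sqrt{1+\Phi(\rho)}$ satisfies, $P^*$-a.s.,
$$\int_0^T\!\!\int p(v)\,\|s_t(\cdot+v)-s_t\|_{L^2}^2\,dv\,dt<\infty.$$

\vskip .1cm
{\it Step 3.} For $v\in\R^n$ and $v'\in[2\|v\|,3\|v\|]^n$, both $v'$ and $v+v'$ lie in the positive orthant and have norm comparable to $\|v\|$. Writing $v=(v+v')-v'$ and averaging over $v'$, we may replace $p(v)$ by $\|v\|^{-n-\alpha}$ in the last display. Thus, $P^*$ is supported on energy solutions. By Theorem \ref{unique} and continuity of paths, all limit points are the same point mass. The bounds on $\rho$ follow by comparison with constant solutions. \qed

\section{Uniqueness: Proof of Theorem \ref{unique}}\label{uniq_sect}

We derive entropy inequalities in which the long jumps are kept as a source term, as in Alibaud \cite{Ali}, by the time discretization of Alt and Luckhaus \cite{AL}. We then double the variables as in \cite{Kruz}. For $0<\epsilon<r\leq\infty$, define the locally integrable function
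$$\cN_{\epsilon,r}\rho(u)=\int_{\epsilon<\|v\|<r}p(v)\,\cJ\big(\rho(u-v),\rho(u),\rho(u+v)\big)\,dv.$$
Equation \eqref{weak} says that $\partial_t\rho=\lim_{\epsilon\downarrow0}\cN_{\epsilon,r}\rho+\cN_{r,\infty}\rho$ in distributions, with initial datum $\rho_0$.

Let $\mathsf H$ be the Heaviside function, with $\mathsf H(0)=1/2$. We will show, for $k\in\I$, $0<r<1$, test functions $G\geq0$, and either sign, that
\begin{equation}\label{alibaud}
\int(\rho_0-k)_\pm G_0+\iint\Big[(\rho-k)_\pm\partial_tG\pm\mathsf H\big({\pm}(\rho-k)\big)G\,\cN_{r,\infty}\rho\Big]\geq-Cr^{1-\alpha}\|\nabla G\|_\infty\iint_{O_G}(k+\rho).
\end{equation}
Here, $O_G$ is the set of points within spatial distance $1$ of the support of $G$.

\vskip .2cm
{\it Step 1.} Fix $r$ and $G$, and a ball $\Omega$ containing the $3$-neighborhood of the spatial support of $G$. Let $\cH=L^2(0,T;H^{\alpha/2}(\Omega))$, and let $\cV$ consist of the bounded elements of $\cH$ which vanish within distance $2$ of $\partial\Omega$. Put
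$$\cA^\pm_\epsilon a(u)=\int_{\epsilon<\|v\|<r}p(v)\big(a(u\pm v)-a(u)\big)dv,\qquad \cC_\epsilon(a)(u)=\int_{\epsilon<\|v\|<r}p(v)\big(a(u-v)-a(u)\big)^2dv,$$
omitting the subscript when $\epsilon=0$. At frequency $z$, the symbols of $\cA^\pm_\epsilon$ are bounded by $C\|z\|^\alpha$, and they converge as $\epsilon\downarrow0$. So, for $a\in\cH$ and $\xi\in\cV$, $\iint\xi\cA_\epsilon^\pm a$ has a limit $(\cA^\pm a,\xi)$, bounded by $C\|a\|_\cH\|\xi\|_\cH$. Also,
\begin{equation}\label{algebra}
\cN_{\epsilon,r}\rho=\Psi(\rho)\cA^-_\epsilon\Phi(\rho)+c\,\Phi(\rho)\cA^+_\epsilon\Phi(\rho),\qquad \cA^-_\epsilon(a^2)=2a\cA^-_\epsilon a+\cC_\epsilon(a).
\end{equation}

We use two elementary facts.
\begin{enumerate}[(a)]
\item Lipschitz maps, and products of uniformly bounded functions, preserve boundedness in $\cH$. A bounded sequence in $\cH$ which converges in measure converges weakly.
\item Let $a\geq1$ belong to $L^2(0,T;H^{\alpha/2}_{loc})$, and let $a_j^2$ be the convolution of $a^2$ with an approximate identity in space or in time. Then $a_j\to a$ in $\cH$.
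\end{enumerate}
In (b), $a$ is extended by $1$ to other times. To see (b), note that by Minkowski's inequality $|a_j(u)-a_j(u')|^2$ is at most the corresponding average of translates of $|a(u)-a(u')|^2$. The generalized dominated convergence theorem then applies.

If $a$ is as in (b), and the distribution $\cA^-(a^2)$ is locally integrable, then for $\xi\in\cV$ and $B\geq1$,
\begin{equation}\label{square}
\iint\cA^-(a^2)\,\xi\min(1,B/a)=2\big(\cA^-a,(a\wedge B)\xi\big)+\iint\cC(a)\,\xi\min(1,B/a).
\end{equation}
Indeed, this follows from \eqref{algebra} when $a$ is smooth in space, and in general from (a) and (b) by mollifying $a^2$.

\vskip .2cm
{\it Step 2.} Let $S(a)=\int(k'-a)_+\varpi(k')dk'$, where $\varpi$ is a smooth probability density supported in $[-A,A]$. Let $s=\sqrt{1+\Phi(\rho)}$. Since $\Phi'>0$, $S'(\rho)$ is a Lipschitz function of $s$, and so $\xi:=S'(\rho)G\in\cV$. We claim that
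\begin{equation}\label{chain}
-\int S(\rho_0)G_0-\iint S(\rho)\partial_tG\leq\lim_{\epsilon\downarrow0}\iint\xi\,\cN_{\epsilon,r}\rho+\iint\xi\,\cN_{r,\infty}\rho.
\end{equation}
At negative times, set $\rho=\rho_0$ and $s=1$, and let the right side of the equation vanish. Then $D_\theta\rho=(\rho_t-\rho_{t-\theta})/\theta$ is the average of that right side over $(t-\theta,t)$. As $\theta\downarrow0$, $\iint G\,D_\theta S(\rho)$ tends to the left side of \eqref{chain}. By convexity, $G\,D_\theta S(\rho)\leq\xi D_\theta\rho$.

Suppose $c>0$. Then $\Phi(\rho)$ is bounded and lies in $\cH$. Let $\xi^\theta$ be the average of $\xi$ over $(t,t+\theta)$. By \eqref{algebra}, mollifying $\xi$ and using (a),
$$\iint\xi D_\theta\rho=\big(\cA^-\Phi(\rho),\Psi(\rho)\xi^\theta\big)+c\big(\cA^+\Phi(\rho),\Phi(\rho)\xi^\theta\big)+\iint\xi^\theta\cN_{r,\infty}\rho.$$
Letting $\theta\downarrow0$ and using (a) again gives \eqref{chain}.

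\vskip .2cm
{\it Step 3.} Suppose $c=0$, so that $\Phi(\rho)$ may be unbounded. Let $s_\theta^2$ be the average of $s^2$ over $(t-\theta,t)$. We first show, for large $B$, that
\begin{equation}\label{exceptional}
\big|\{G>0,\ \rho\leq A,\ s_\theta>B\}\big|\leq C\theta/B.
\end{equation}
Let $\bar\rho$ be the average of $\rho$ over $(t-2\theta,t)$. Let $a^2$ and $\bar\cN$ be the averages of $s^2$ and $\cN_{r,\infty}\rho$ over $t'\in(t-2\theta,t)$ with density $(t'-t+2\theta)/(2\theta^2)$. Then
$$\rho-\bar\rho=\theta\big(\cA^-(a^2)+\bar\cN\big),\qquad s_\theta^2/2\leq a^2\leq1+2\kappa\bar\rho,\qquad \|a\|_\cH\leq C.$$
Put $a_*^2=2+4\kappa(A+1)$. On the set $\{\rho\leq A+1,\ a\geq a_*\}$, we have $\bar\rho-\rho\geq a^2/(4\kappa)$. Taking a product of Lipschitz cutoffs, choose $\xi'\in\cV$ which vanishes off this set, equals $1$ on $\{G>0,\ \rho\leq A,\ a\geq a_*+1\}$, and satisfies $0\leq\xi'\leq1$ and $\|\xi'\|_\cH\leq C$. By \eqref{square} with $B=1$,
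$$\frac1{4\kappa}\iint a\,\xi'\leq\iint(\bar\rho-\rho)\frac{\xi'}a\leq C\theta,$$
which implies \eqref{exceptional}.

Now let $\chi=\min(1,B/s_\theta)$. On $\I$, the function $S$ is bounded and nonnegative, and it vanishes above $A$. Hence,
$$G\,D_\theta S(\rho)\leq\chi\,\xi D_\theta\rho+C\theta^{-1}\one(G>0,\ \rho\leq A,\ s_\theta>B).$$
Integrate, apply \eqref{square} to $s_\theta$, and let $\theta\downarrow0$ using (a), (b) and \eqref{exceptional}. If $B$ is so large that $s\leq B$ where $\xi\neq0$, the left side of \eqref{chain} is at most
$$2(\cA^-s,s\xi)+\iint\cC(s)\xi+\iint\xi\,\cN_{r,\infty}\rho+\frac CB.$$
Letting $B\uparrow\infty$ and recalling \eqref{algebra}, we obtain \eqref{chain}.

\vskip .2cm
{\it Step 4.} Apply \eqref{CM} with $\mathbf a$ constant, equal to the point $\bar k$ of $\I$ nearest to $k'$. This gives
$$S'(\rho)\,\cN_{\epsilon,r}\rho\leq-\int\cN_{\epsilon,r}(\rho\wedge\bar k)\,\varpi(k')\,dk'.$$
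Moving the differences onto $G$, the limit in \eqref{chain} is at most $Cr^{1-\alpha}\|\nabla G\|_\infty|O_G|\int\bar k\,\varpi(k')dk'$. Let $\varpi$ concentrate symmetrically at $k$, to get \eqref{alibaud} with the lower sign. Adding \eqref{weak} gives it with the upper sign.

Shrinking the time support of $G$ to $\{0\}$ in \eqref{alibaud} shows that $\operatorname{ess\,lim\,sup}_{t\downarrow0}\int|\rho_t-k|G_0\leq\int|\rho_0-k|G_0$. Approximating $\rho_0$ in $L^1_{loc}$ by continuous functions and using a partition of unity, we conclude that $\rho_t\to\rho_0$ in $L^1_{loc}$ as $t\downarrow0$ outside a null set.

\vskip .2cm
{\it Step 5.} Take $G=\phi(t,u)\iota(t-t',u-u')$, where $0\leq\phi\in C_c^\infty((0,T)\times\R^n)$ and $\iota$ is a mollifier. Use \eqref{alibaud} with the upper sign for $\rho$ and $k=\rho'(t',u')$, and with the lower sign for $\rho'$ and $k=\rho(t,u)$. Integrate in the remaining variables and add. By \eqref{CM} and the change of variables $(u,u')\mapsto(u+v,u'+v)$, the sum of the two source terms is at most the integral of
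$$p(v)\,\iota\,\big|\phi_t(u+v)-\phi_t(u)\big|\,\Big|F\big(\rho(u)\vee\rho'(u'),\rho(u+v)\vee\rho'(u'+v)\big)-F\big(\rho'(u'),\rho'(u'+v)\big)\Big|.$$
This bound does not depend on $r$. Let $r\downarrow0$, and then let $\iota$ concentrate. As $F$ is Lipschitz,
$$\iint(\rho-\rho')_+\big(\partial_t\phi+C\mathcal D\phi\big)\geq0,\qquad\text{where }\ \mathcal D\phi(u)=\int_{\R^n}\frac{|\phi(u+v)-\phi(u)|}{\|v\|^{n+\alpha}}\,dv.$$
Let $\chi_R$ be a smooth cutoff to the ball of radius $R\geq 1$. Since $\alpha<1$, $\|\nabla\vartheta\|\leq C\vartheta$ and $\vartheta*\vartheta\leq C\vartheta$, we have $\mathcal D(\vartheta\chi_R)\leq C\vartheta$ uniformly in $R$. Take $\phi$ to be $\vartheta\chi_R$ times an approximation of $\one_{(0,t)}$, use Step 4, and let $R\uparrow\infty$. Then $y(t)=\int(\rho_t-\rho'_t)_+\vartheta$ satisfies $y(t)\leq y(0)+C\int_0^ty$ for a.e. $t$, and Gronwall's lemma finishes the proof. \qed

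\section{Proof outline: Hydrodynamic limit when $\alpha=1$}\label{outline1}

From now on, $\alpha=1$, \eqref{LG} holds, and $N$ is large.

\vskip .2cm
{\it Step 1.} We first choose the scales. For $r\in\{1,2,4,\ldots\}$, let
$$D(r)=\frac1{rN^2}+\frac1{N^n}\int_0^T\sum_x\sum_{r<|d|\leq6r}p(d)I_{x,x+d}(f_t)\,dt.$$
By \eqref{ent},
\begin{equation}\label{sumD}
\sum_rD(r)\leq C/\gamma_N.
\end{equation}
The sum of $1/i$ over $(\log N)^{1/2}\leq i\leq(\log N)^{3/4}$ diverges with $N$. Hence, there is $\ell=2^i$, with $i$ in this range, such that
\begin{equation}\label{scale}
\gamma_ND(\ell)\log\ell\longrightarrow0.
\end{equation}
Note that $\ell=N^{o(1)}$, while $\ell$ exceeds every power of $\log N$.

Let $\Lambda_\ell=[-\ell,\ell]^n\cap\Z^n$, and let $\omega$ be the probability weight proportional to $\prod_i(1-|x_i|/\ell)_+^2$. Define the block density and block rates by
$$\eta^\ell(x)=\sum_y\omega(y)\eta(x+y),\qquad j_d(x)=\sum_y\omega(y)\,g(\eta(x+y))\,h(\eta(x+y+d)),$$
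so that
\begin{equation}\label{cont}
L\eta^\ell(x)=\sum_dp(d)\big(j_d(x-d)-j_d(x)\big).
\end{equation}
Finally, choose $J$ with $\gamma_N\leq2^J<2\gamma_N$, and let $P=[0,2^J)^n\cap\Z^n$. Write $\ap{u}$ for the average of a field $u$ over $P$, and $\ap{u,u'}=\ap{uu'}$.

\vskip .2cm
{\it Step 2.} Let $\varpi$ be a continuous probability density with compact support in $(0,M_0)$, and put
$$S(a)=\int(a-k)_+\varpi(k)\,dk,\qquad q(a)=\int\big(\Phi\Psi(a\vee k)-\Phi\Psi(k)\big)\varpi(k)\,dk.$$
The main input is the following, proved in Section \ref{ent_sect}.

\begin{thm}\label{micro}
There are a local Lipschitz function $\cS$, local functions $\cQ_d$, and a function $\cR\geq0$, all depending on $N$, such that
\begin{equation}\label{micro_ineq}
L\cS\leq\sum_dp(d)\big(\tau_{-d}\cQ_d-\cQ_d\big)+\cR .
\end{equation}
Moreover, $\sup_d\av{|\cQ_d|}\leq C$, and the three quantities
$$\sup_\eta\big|\cS-\ap{S(\eta^\ell)}\big|,\qquad \gamma_N\av\cR,\qquad \sup_{d>0,\ |d|\leq N/\log^2N}\av{\,|\cQ_d-\ap{q(\eta^\ell)}|\,}$$
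vanish as $N\uparrow\infty$. The same holds for $S(a)=a$ and $q=\Phi\Psi$, with $\cR=0$ and equality in \eqref{micro_ineq}.
\end{thm}

{\it Step 3.} Let $\upsilon^N_{t,u}$ be the law of $\eta^\ell_t(\lfloor Nu\rfloor)$. Along a subsequence, $\upsilon^N$ converges as a Young measure to a family $\upsilon_{t,u}$ of probability measures on $\I$. By \eqref{UI}, the convergence extends to continuous functions of linear growth.

For a test function $G\geq0$, take expectations in Dynkin's formula for $N^{-n}\sum_zG_t(z/N)\tau_z\cS(\eta_t)$, and use \eqref{micro_ineq}. The contribution of $\cR$ vanishes. After summation by parts, the flux term is
$$E^N\int_0^T\frac{\gamma_N}{N^n}\sum_{z,d}p(d)\Big[G_t\Big(\frac{z+d}N\Big)-G_t\Big(\frac zN\Big)\Big]\tau_z\cQ_d(\eta_t)\,dt.$$
The jumps with $|d|>N/\log^2N$ contribute $O(\log\log N/\log N)$. For the others, we expand $G$ to first order, replace $\cQ_d$ by $\ap{q(\eta^\ell)}$, and use that $(\gamma_N/N)\sum_{|d|\leq N/\log^2N}d\,p(d)\to\mathbf m$. The averages over $P$ may be removed since $2^J=o(N)$. At time $0$, the law of large numbers applies to $\eta_0^\ell$. We obtain
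\begin{equation}\label{mv}
\int S(\rho_0)G_0+\iint\Big[\upsilon_{t,u}(S)\,\partial_tG+\upsilon_{t,u}(q)\,\mathbf m\cdot\nabla G\Big]\geq0.
\end{equation}
Equality holds for $S(a)=a$ and $q=\Phi\Psi$. Letting $\varpi$ concentrate, \eqref{mv} holds for $S(a)=(a-k)_+$ and $q(a)=\Phi\Psi(a\vee k)-\Phi\Psi(k)$, for each $k\in\I$.

\vskip .2cm
{\it Step 4.} Take $k=\sup\rho_0$. Then $S(\rho_0)=0$ and $|q|\leq CS$. Choosing $G$ in \eqref{mv} to approximate the indicator of a truncated backward cone of sufficiently large speed, we get $\upsilon_{t,u}(S)=0$ a.e. So $\upsilon$ is supported in $[0,\sup\rho_0]$. Since $|a-k|=2(a-k)_+-(a-k)$, \eqref{mv} now holds for every $k\in\R$ with
$$S(a)=|a-k|,\qquad q(a)={\rm sgn}(a-k)\big(\Phi\Psi(a)-\Phi\Psi(k)\big),$$
where $\Phi\Psi$ is extended to a $C^1$ function on $\R$.

We use DiPerna's theorem \cite{DiP}, in the form given by Eymard, Gallou\"et and Herbin \cite{EGH}: \emph{for a $C^1$ flux and $\rho_0\in L^\infty$, a Young measure with bounded support which satisfies these inequalities, initial term included, equals $\delta_{\rho(t,u)}$ a.e., where $\rho$ is the entropy solution.} Thus the limit does not depend on the subsequence, and for every $R$,
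$$E^N\int_0^T\!\!\int_{|u|\leq R}\big|\eta^\ell_t(\lfloor Nu\rfloor)-\rho(t,u)\big|\,du\,dt\longrightarrow0.$$
Therefore, under any limit point of $\{P^N\}$, we have $\pi_t=\rho(t,u)du$ for a.e. $t$. Both sides are continuous in $t$ (cf. Subsection \ref{tight}), and Theorem \ref{main1} follows. \qed

\section{Quantitative $1$-block and $2$-block estimates}\label{blocks}

Fix $A$ such that $\varpi$ is supported in $[0,A]$. We truncate densities at a level $A_1$ and rates at a level $A_2$. If $M_0=\infty$, let $A_2=\kappa(A+1)$ and $A_1=A_2/c_0\geq A+1$. If $M_0<\infty$, let $A_2=\kappa M_0$ and $A_1=M_0$, so that the truncations have no effect. In both cases, let $A_3=2+4\kappa A_1$. Put $\hat\eta=\eta^\ell\wedge A_1$, $\hat F=F\wedge A_2$, and
$$V_d(x)=j_d(x)\wedge A_2-\hat F\big(\hat\eta(x),\hat\eta(x+d)\big),\qquad W_d(x)=\hat\eta(x+d)-\hat\eta(x).$$
With $\epsilon=\ell^{-1/5}$ and $a_d=\min(1,|d|/\ell)$, the parts of these fields above the noise level are
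$$V_d^\sharp=V_d\one(|V_d|>\epsilon),\qquad W_d^\sharp=W_d\one(|W_d|>\epsilon a_d).$$

For $d\in\Z^n$, let $r_d$ be the least power of $2$ which is at least $\ell\vee|d|$. Let $M^{(d)}$ be the function $M$ of Lemma \ref{res} for the sets
$$\Lambda=\Lambda_\ell\cup(\Lambda_\ell+d),\qquad\Lambda'=(3r_d,4r_d]^n\cap\Z^n,$$
and let $Y_d=M^{(d)}\one\big(M^{(d)}>A_3,\ \eta^\ell(0)\wedge\eta^\ell(d)\leq A_1\big)$.

\begin{prop}\label{block}
Uniformly in $d\neq0$,
$$\av{V_d^\sharp(0)^2}\leq C\ell D(\ell),\qquad\av{W_d^\sharp(0)^2}\leq Ca_d^2\,r_dD(r_d),\qquad\av{Y_d}\leq Cr_dD(r_d).$$
\end{prop}

By \eqref{sumD}, and since $|W_d|\leq A_1$, the second bound implies
\begin{equation}\label{twoblock}
\av{W_d^\sharp(0)^2}\leq C\min(1,|d|/\gamma_N).
\end{equation}

\begin{proof}
Write $r=r_d$, $M=M^{(d)}$ and $b=\Av_{\Lambda'}g(\eta(y))$. In Steps 1 and 2, we allow the sets with $d=0$. All differences $y-x$ lie in $(r,6r]^n$, where $p\geq C^{-1}r^{-n-1}$. Also, $e^{-\ell^{1/4}/4}\leq N^{-2}\leq rD(r)$. So, for $U$ as in Lemma \ref{res} with $m=\ell$,
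\begin{equation}\label{res1}
\av{U^2M^{-1}\one(|U|>\ell^{-1/4}M)}\leq CrD(r).
\end{equation}
Call $X$ \emph{$r$-small} if $\av{X^2\one(|X|>C\ell^{-1/4})}\leq CrD(r)$ for some $C$ independent of $d$ and $N$. By \eqref{res1}, $U\one(M\leq A_3)$ is $r$-small. If $X_1,X_2$ are $r$-small and $|X|\leq C(|X_1|+|X_2|)$, then so is $X$.

\vskip .2cm
{\it Step 1.} If $M_0<\infty$, then $M\leq A_3$ and $Y_d=0$. Otherwise $h\equiv1$. For $y_0\in\{0,d\}$, the weights $w_x=|\Lambda|\omega(x-y_0)$ and $w_x=1$ give
$$U_1=\sum_x\omega(x-y_0)g(\eta(x))-b,\qquad U_2=\Av_\Lambda g(\eta(x))-b.$$
If $\eta^\ell(y_0)\leq A_1$, then $M=1+U_2+2b\leq1+2\kappa A_1+U_2-2U_1$. If also $M>A_3$, one of $|U_1|,|U_2|$ is at least $M/6$. Hence, \eqref{res1} gives the bound on $Y_d$. In particular, $\sqrt{Y_d}$ is $r$-small.

\vskip .2cm
{\it Step 2.} Let $v(j)=j$; when $M_0<\infty$, allow also $v=g$. Let $\bar v(b)$ be the mean of $v$ under $\Theta_{\Phi^{-1}(b)}$. Let $\beta_x$ be uniformly bounded coefficients. They are deterministic or, when $M_0<\infty$, may depend on $\eta(x+d')$ for a fixed $d'\neq0$. We claim that
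\begin{equation}\label{stein}
\one(M\leq A_3)\Av_\Lambda\beta_x\big(v(\eta(x))-\bar v(b)\big)\quad\text{is $r$-small.}
\end{equation}

Consider the equation
\begin{equation}\label{poisson}
(1-cb)\,g(j)\varphi_b(j-1)-b\,h(j)\varphi_b(j)=v(j)-\bar v(b).
\end{equation}
It has a solution which is bounded and Lipschitz in $b$, uniformly in $j$, for $b$ in bounded sets. Indeed, if $M_0<\infty$, it is the Poisson equation, written for increments, of a finite birth and death chain. For every $b\in[0,1/c]$, endpoints included, this chain has the unique stationary law $\Theta_{\Phi^{-1}(b)}$. So \eqref{poisson} is a nonsingular linear system for $\varphi_b(0),\ldots,\varphi_b(M_0-1),\bar v(b)$, and its solution is smooth in $b$. If $M_0=\infty$, take
$$\varphi_b(j)=\sum_{i>j}\frac{\big(i-\Phi^{-1}(b)\big)\,b^{\,i-j-1}}{g(j+1)\cdots g(i)}.$$
By \eqref{LG}, the denominator is at least $c_0^{i-j}\,i\,(i-j-1)!$, which gives the required bounds.

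Let $\chi$ be a Lipschitz cutoff, equal to $1$ below $A_3$ and to $0$ above $A_3+1$. Take
$$w_x=\chi(M)\beta_x\varphi_b(\eta(x)),\qquad U=\chi(M)\Av_\Lambda\beta_x\big(v(\eta(x))-\bar v(b)\big).$$
Only configurations with $M\leq A_3+2$ matter, and for these $\Av_\Lambda\eta(x)\leq C$ by \eqref{LG}. The removal of a particle changes $M$, $b$ and $U$ by $O(1/\ell)$. Removal at $x$ does not affect $\beta_x$, and removal at $y$ affects it only if $y=x+d'$. Since $\Av_{\Lambda'}h(\eta(y))=1-cb$, \eqref{poisson} gives $U_w=U+O(1/\ell)$. So \eqref{res1} applies, and \eqref{stein} follows.

\vskip .2cm
{\it Step 3.} Use \eqref{stein} with $v(j)=j$ and $\beta_x=|\Lambda|(\omega(x-d)-\omega(x))/a_d$. These coefficients sum to zero, so $\one(M\leq A_3)W_d(0)/a_d$ is $r$-small. Next, $W_d(0)$ vanishes unless $\eta^\ell(0)\wedge\eta^\ell(d)\leq A_1$. Moreover, by Minkowski's inequality, the Lipschitz bound on $\sqrt\omega$, and \eqref{LG},
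$$W_d(0)^2\leq4A_1\Big(\sqrt{\eta^\ell(d)}-\sqrt{\eta^\ell(0)}\Big)^2\leq4A_1\sum_x\Big(\sqrt{\omega(x-d)}-\sqrt{\omega(x)}\Big)^2\eta(x)\leq Ca_d^2M.$$
Thus $\one(M>A_3)|W_d(0)|/a_d\leq C\sqrt{Y_d}$. Hence, $W_d(0)/a_d$ is $r$-small, which gives the bound on $W_d^\sharp$.

\vskip .2cm
{\it Step 4.} For $V_d$, we use the sets with $d=0$, so that $r=\ell$. Let $g^\ell,h^\ell$ be the $\omega$-averages of $g,h$. By \eqref{stein}, $\one(M\leq A_3)(\Phi(\eta^\ell(0))-b)$ is $\ell$-small. So is $\one(M\leq A_3)(g^\ell(0)-b)$: use \eqref{stein} with $v=g$ if $M_0<\infty$, and \eqref{res1} with $U_1$ otherwise.

If $M_0=\infty$, then $V_d(0)=g^\ell(0)\wedge A_2-\Phi(\eta^\ell(0))\wedge A_2$. By \eqref{LG}, this vanishes when $\eta^\ell(0)>A_1$. Hence, it is at most $C\sqrt{Y_0}$ in size when $M>A_3$, and so it is $\ell$-small.

If $M_0<\infty$, then $h^\ell(d)-\Psi(\eta^\ell(d))=-c\,\tau_d\big(g^\ell(0)-\Phi(\eta^\ell(0))\big)$ is $\ell$-small. So is $j_d(0)-b\,h^\ell(d)$, by \eqref{stein} with $v=g$ and $\beta_x=|\Lambda|\omega(x)h(\eta(x+d))$. Combining these, $V_d(0)$ is $\ell$-small.
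\end{proof}

The scale $\ell$ does not depend on $A$, and $j_d,\Phi\Psi(\eta^\ell)\leq\kappa\eta^\ell$. Therefore, Proposition \ref{block} with $A$ arbitrarily large, \eqref{twoblock} and \eqref{UI} give
\begin{equation}\label{oneblock}
\sup_{0<|d|\leq N/\log^2N}\av{\,|W_d(0)|+|j_d(0)-\Phi\Psi(\eta^\ell(0))|\,}\longrightarrow0.
\end{equation}

\section{A hierarchical entropy}\label{tree}

The dyadic subcubes of $P$ form a tree, whose root is $P$ and whose leaves are the sites. Write $Q^+$ for the parent of a cube $Q$, and $2^{i(Q)}$ for its side. Set
$$\delta=(\log N)^{-6},\qquad\delta_i=(J-i)\delta,\qquad\Delta=J\delta\leq C(\log N)^{-5}.$$
Let $[a]_b=\max(-b,\min(a,b))$. For a field $u:P\to\R$, define
\begin{equation}\label{Gamma}
\Gamma(u)=\frac1{|P|}\max_\sigma\Big\{\sum_{x\in P}\sigma_xu(x)-\sum_{Q\neq P}\delta_{i(Q)}|Q|\,|\sigma_Q-\sigma_{Q^+}|\Big\},
\end{equation}
where $\sigma$ assigns a spin $0$ or $1$ to every cube. Let $\mathcal E_u(\sigma)$ be the expression in braces. For $u\leq u'$,
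$$\mathcal E_{u'}(\sigma\vee\sigma')+\mathcal E_u(\sigma\wedge\sigma')\geq\mathcal E_{u'}(\sigma')+\mathcal E_u(\sigma).$$
This standard supermodularity inequality shows that there is a largest maximizer $\sigma(u)$, and that it is nondecreasing in $u$. We regard its values at the leaves as a field on $\Z^n$, equal to zero off $P$.

\begin{lem}\label{Gamma_lem}
\begin{enumerate}[(i)]
\item $\Gamma(u')\geq\Gamma(u)+\ap{\sigma(u),u'-u}$, and $0\leq\ap{u_+}-\Gamma(u)\leq\Delta$.
\item $\sigma_x(u)=1$ if $u(x)>\Delta$, and $\sigma_x(u)=0$ if $u(x)<-\Delta$. Also, $\sigma(u)=\sigma([u]_{2\Delta})$.
\item If $\Av_Q|u-a|<\delta/(2^n+1)$ for some constant $a$, then all children of $Q$ have spin $\sigma_Q(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (i), and $\Gamma(u)\leq\ap{u_+}$, are clear. For the remaining bound, give spin $1$ to the leaves where $u>0$ and spin $0$ to all other cubes.

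Flipping a leaf changes the penalty by at most $\Delta$, so every maximizer takes the values stated in (ii). On configurations with these values, $\mathcal E_u-\mathcal E_{[u]_{2\Delta}}$ is constant. Thus the two problems have the same maximizers.

For (iii), let $|Q|m_Q$ be the optimal value for the subtree rooted at $Q$ given $\sigma_Q=1$, minus that given $\sigma_Q=0$. Then $m_x=u(x)$, and if $i(Q)=i\geq1$, $m_Q$ is the average of $[m_{Q'}]_{\delta_{i-1}}$ over the children $Q'$. Suppose that a maximizer has $\sigma_Q=0$ and $\sigma_{Q'}=1$. Optimality forces $m_Q\leq\delta_i$ and $m_{Q'}\geq\delta_{i-1}$, so
$$[m_{Q'}]_{\delta_{i-1}}-m_Q\geq\delta .$$
The left side vanishes if $u\equiv a$ on $Q$. As truncations are contractions, it is at most $\Av_{Q'}|u-a|+\Av_Q|u-a|\leq(2^n+1)\Av_Q|u-a|$, a contradiction. The opposite case is symmetric.
\end{proof}

Now superpose the levels $k$, and define
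$$\mathsf S(u)=\int\Gamma(u-k)\varpi(k)\,dk,\qquad\psi_x(u)=\int\sigma_x(u-k)\varpi(k)\,dk\in[0,1].$$

\begin{lem}\label{Lip}
The function $\mathsf S$ is convex, with gradient $\psi$ with respect to $\ap{\cdot,\cdot}$. The map $\psi$ is $\|\varpi\|_\infty$-Lipschitz in both $\ell^\infty(P)$ and $\ell^2(P)$.
\end{lem}

\begin{proof}
The threshold $k_x(u)=\sup\{k:\sigma_x(u-k)=1\}$ is nondecreasing in $u$ and commutes with the addition of constants. Hence, it is a contraction in the supremum norm. Since $\psi_x=\int_{-\infty}^{k_x}\varpi$, the $\ell^\infty$ bound follows. By Lemma \ref{Gamma_lem}(i), $\psi$ is a continuous selection of subgradients, and so it is the gradient. Its derivative, defined a.e., is therefore a symmetric matrix. The $\ell^2$ operator norm of such a matrix is at most its $\ell^\infty$ operator norm.
\end{proof}

Our entropy is $\cS(\eta)=\mathsf S(\eta^\ell)$. By Lemma \ref{Gamma_lem},
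\begin{equation}\label{S_close}
\big|\cS-\ap{S(\eta^\ell)}\big|\leq\Delta,\qquad\text{and}\qquad\sigma(\eta^\ell-k)=\sigma(\hat\eta-k)\ \text{ for }k\in[0,A].
\end{equation}

\subsection{Interfaces}
Call a cube $Q$ \emph{rough} if $\Av_{x,y\in Q}|\hat\eta(x)-\hat\eta(y)|>2^{-n-3}\delta$. A \emph{wall} is either $P$ or a child of a rough cube. A subset of $\Z^n$ is \emph{split} if some wall contains some, but not all, of its points.

By Lemma \ref{Gamma_lem}(iii), a cube which is not a wall has the same spin as its parent. Following the path in the tree between two leaves, we see that \emph{the fields $\sigma(\hat\eta-k)$ and $\psi(\hat\eta)$ are constant on every set which is not split}. This remains true, with the same walls, if $\hat\eta$ is perturbed by at most $2^{-n-3}\delta$. In particular, it remains true after one jump.

Measure the total surface of the walls by
$$\cW=\frac1{|P|}\sum_{\text{walls }Q}2^{(n-1)i(Q)},\qquad\text{and put}\qquad\Xi=\sum_dp(d)\min(1,|d|\cW).$$
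A cube of side $s$ splits at most $Cs^{n-1}|d|$ of the pairs $\{x,x+d\}$. It splits at most $C(\ell s)^{n-1}(\ell+|d|)$ of the sets $z+\{-d,0,d\}+\Lambda_{2\ell}$. As $a_d^2(\ell+|d|)\leq2|d|$, it follows that
\begin{align}
\sum_d\frac{p(d)}{|P|}\,\#\big\{x\in\Z^n:\{x,x+d\}\text{ is split}\big\}&\leq C\,\Xi,\label{pairs}\\
\sum_d\frac{p(d)a_d^2}{|P|}\,\#\big\{z\in P:z+\{-d,0,d\}+\Lambda_{2\ell}\text{ is split}\big\}&\leq C\ell^{n-1}\Xi.\label{triples}
\end{align}

\begin{lem}\label{sparse}
We have $\gamma_N\av\Xi\leq C(\log N)^{14}$.
\end{lem}

\begin{proof}
Since $\epsilon=o(\delta)$, a rough cube has $\Av_{x,y\in Q}W^\sharp_{y-x}(x)^2\geq\delta^2/C$. By \eqref{twoblock},
$$\av{\one(Q\text{ is rough})}\leq C\delta^{-2}2^{i(Q)}/\gamma_N.$$
There are $2^{-ni}|P|$ cubes of side $2^i$. Summing over $i$ gives $\av\cW\leq CJ\delta^{-2}/\gamma_N$. Finally, $\Xi\leq C\cW\log N+C/N$.
\end{proof}

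\section{Entropy condition: Proof of Theorem \ref{micro}}\label{ent_sect}

For $S(a)=a$, take $\cS=\ap{\eta^\ell}$ and $\cQ_d=\ap{j_d}$, and use \eqref{cont} and \eqref{oneblock}. We turn to the entropy $\cS$ of Section \ref{tree}.

Write $\nabla_dX=\tau_{-d}X-X$, so that for our fields $\nabla_dX(x)=X(x-d)-X(x)$. Let $\psi=\psi(\eta^\ell)=\psi(\hat\eta)$. Call a function $X\geq0$ \emph{negligible} if $\gamma_N\av X\to0$. By Lemma \ref{sparse}, the functions $\ell^{-1}\Xi$, $\epsilon\Xi$ and $\Delta^3\Xi$ are negligible.

\vskip .2cm
{\it Step 1.} We begin with the It\^o correction. A jump from $x$ to $x+d$ adds to $\eta^\ell$ the field $\phi(z)=\omega(x+d-z)-\omega(x-z)$. This field sums to zero, is bounded by $Ca_d\ell^{-n}$, and is supported in $Z=x+\{0,d\}+\Lambda_\ell$. Let $\psi'=\psi(\eta^\ell+\phi)$. By convexity, the change in $\cS$ is at most
$$\ap{\psi,\phi}+\ap{\psi'-\psi,\phi}.$$
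If $Z$ is not split, then $\psi'-\psi$ is constant on $Z$, and the second term vanishes. If $Z$ is split, then so is $z+\{-d,0,d\}+\Lambda_{2\ell}$ for each $z\in Z$. In any case, $|\psi'-\psi|\leq Ca_d\ell^{-n}$ by Lemma \ref{Lip}, and $\psi'_z=\psi_z$ when $\eta^\ell(z)>A_1$ by Lemma \ref{Gamma_lem}(ii).

If $\eta^\ell(z)\leq A_1$, the sum of $g(\eta(x))$ over those $x$ for which $z\in Z$ is at most $C\ell^n(1+\tau_zY_{-d})$. Summing over all jumps, and using \eqref{cont} and \eqref{triples},
\begin{equation}\label{ito}
L\cS\leq\sum_dp(d)\ap{\psi,\nabla_dj_d}+\frac C\ell\,\Xi+\frac C{\ell^n}\sum_dp(d)a_d^2\Av_{z\in P}\tau_zY_{-d}.
\end{equation}
Since $\sum_dp(d)a_d^2r_dD(r_d)\leq C\sum_rD(r)$, the last term is negligible by Proposition \ref{block} and \eqref{sumD}.

In the first term, we decompose
$$j_d(x)=(j_d(x)-A_2)_++(V_d-V_d^\sharp)(x)+V_d^\sharp(x)+\hat F\big(\hat\eta(x),\hat\eta(x+d)\big).$$

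\vskip .1cm
{\it Step 2.} If $x\in P$ and $j_d(x)>A_2$, then $\eta^\ell(x)>A+1$, and so $\psi_x=1$. Hence,
$$\ap{\psi,\nabla_d(j_d-A_2)_+}\leq\nabla_d\ap{(j_d-A_2)_+}.$$
For the second part, summation by parts gives
$$\ap{\psi,\nabla_d(V_d-V_d^\sharp)}\leq\frac\epsilon{|P|}\sum_{x\in\Z^n}|\psi_{x+d}-\psi_x|.$$
By \eqref{pairs}, its total contribution is at most $C\epsilon\Xi$, which is negligible.

\vskip .2cm
{\it Step 3.} For the third part, we use the choice of $\ell$. As $\hat\eta+W_d=\hat\eta(\cdot+d)$, we have the identity
$$\ap{\psi,\nabla_dV_d^\sharp}=\nabla_d\ap{\psi(\hat\eta+W_d),V_d^\sharp}+\ap{\psi(\hat\eta+W_d)-\psi(\hat\eta),V_d^\sharp}.$$
In the last term, add and subtract $\psi(\hat\eta+W_d^\sharp)$, and use both bounds of Lemma \ref{Lip}. Since $\epsilon|V_d^\sharp|\leq(V_d^\sharp)^2$, this term is at most
$$X_d:=C\ap{(W_d^\sharp)^2}^{1/2}\ap{(V_d^\sharp)^2}^{1/2}+Ca_d\ap{(V_d^\sharp)^2}.$$
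We have $\sum_dp(d)a_d\leq C\ell^{-1}\log\ell$, and $\sum_{d:\,r_d=r}p(d)\leq C/r$ for $r>\ell$. So, by Proposition \ref{block} and \eqref{sumD},
\begin{align*}
\gamma_N\sum_dp(d)\av{X_d}&\leq C\gamma_ND(\ell)\log\ell+C\gamma_N\sum_{r>\ell}\Big(\frac\ell r\Big)^{1/2}\big(D(\ell)D(r)\big)^{1/2}\\
&\leq C\gamma_ND(\ell)\log\ell+C\big(\gamma_ND(\ell)\big)^{1/2}.
\end{align*}
This vanishes by \eqref{scale}.

\vskip .2cm
{\it Step 4a.} We treat the main part one level at a time. Fix $k$ in the support of $\varpi$, and let
$$\sigma=\sigma(\hat\eta-k),\qquad u_k=[\hat\eta-k]_{2\Delta},\qquad\eta^\flat=\hat\eta-u_k.$$
Note that $\eta^\flat$ lies between $\hat\eta$ and $k$. Put $F_1=\Phi'(k)\Psi(k)\geq0$ and $F_2=-\Phi(k)\Psi'(k)\geq0$, and write
\begin{equation}\label{taylor}
\hat F\big(\hat\eta(x),\hat\eta(x+d)\big)=\hat F\big(\eta^\flat(x),\eta^\flat(x+d)\big)+F_1u_k(x)-F_2u_k(x+d)+e_{k,d}(x).
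\end{equation}
The function $\hat F$ is Lipschitz, and equals the smooth function $F$ in a neighborhood of $(k,k)$ of fixed size. Therefore,
\begin{equation}\label{e_bound}
|e_{k,d}(x)|\leq C\Delta\big(|\hat\eta(x)-k|+|\hat\eta(x+d)-k|\big)\leq C\Delta.
\end{equation}

By Lemma \ref{Gamma_lem}(ii), $\sigma_x=1$ at the sites of $P$ where $\eta^\flat>k$, and $\sigma_x=0$ where $\eta^\flat<k$. So \eqref{CM}, for $\hat F$ and with $\mathbf b\equiv k$, applies at each site of $P$. The first term in \eqref{taylor} thus contributes to $\ap{\sigma,\nabla_dj_d}$ at most $\nabla_d\ap{q_{k,d}}$, where
$$q_{k,d}(x)=\hat F\big(\eta^\flat(x)\vee k,\ \eta^\flat(x+d)\vee k\big)-\Phi\Psi(k).$$

\vskip .1cm
{\it Step 4b.} The linear terms in \eqref{taylor} are too large to be estimated by counting interfaces, and we use convexity instead. By Lemma \ref{Gamma_lem}(ii), $\sigma=\sigma(u_k)$. Hence, by Lemma \ref{Gamma_lem}(i),
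$$\ap{\sigma,u_k(\cdot\pm d)-u_k}\leq\tau_{\pm d}\Gamma(u_k)-\Gamma(u_k).$$
As $F_1,F_2\geq0$, the linear terms contribute
$$F_1\ap{\sigma,u_k(\cdot-d)-u_k}+F_2\ap{\sigma,u_k(\cdot+d)-u_k}\leq\nabla_d\big(F_1\Gamma(u_k)-F_2\tau_d\Gamma(u_k)\big).$$
The right side is in conservation form, with a flux of size $O(\Delta)$.

\vskip .2cm
{\it Step 4c.} The remainder contributes $|P|^{-1}\sum_{x\in\Z^n}e_{k,d}(x)(\sigma_{x+d}-\sigma_x)$. The pairs with exactly one point in $P$ give at most $C\Delta\min(1,|d|/\gamma_N)$.

Suppose that both points lie in $P$ and $\sigma_x\neq\sigma_{x+d}$. Then the pair is split, and $k$ is within $\Delta$ of the interval between $\hat\eta(x)$ and $\hat\eta(x+d)$. So, by \eqref{e_bound} and since $\epsilon\leq\Delta$,
$$\int|e_{k,d}(x)|\,|\sigma_{x+d}-\sigma_x|\,\varpi(k)\,dk\leq C\Delta\big(|W_d(x)|+\Delta\big)^2\leq C\Delta W_d^\sharp(x)^2+C\Delta^3$$
for split pairs in $P$, and the integral vanishes for the other pairs in $P$. By \eqref{pairs}, the total contribution of the remainders is at most
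$$C\Delta\sum_dp(d)\Big(\min(1,|d|/\gamma_N)+\ap{(W_d^\sharp)^2}\Big)+C\Delta^3\Xi.$$
By \eqref{twoblock}, $\gamma_N\av{\cdot}$ of the first term is $O(\Delta\log N)$. Hence, this contribution is negligible.

\vskip .2cm
{\it Step 5.} Integrate the bounds of Steps 4a and 4b against $\varpi$, and insert Steps 2--4 in \eqref{ito}. We obtain \eqref{micro_ineq}, with a negligible $\cR$ and
$$\cQ_d=\ap{(j_d-A_2)_+}+\ap{\psi(\hat\eta+W_d),V_d^\sharp}+\int\Big(\ap{q_{k,d}}+F_1\Gamma(u_k)-F_2\tau_d\Gamma(u_k)\Big)\varpi(k)\,dk.$$
Clearly $|\cQ_d|\leq C(1+\ap{\eta^\ell})$, so $\av{|\cQ_d|}\leq C$. For $k$ in the support of $\varpi$, the choice of $A_1$ and $A_2$ gives
$$\Phi\Psi(\eta^\ell\vee k)=\hat F(\hat\eta\vee k,\hat\eta\vee k)+\big(\Phi\Psi(\eta^\ell)-A_2\big)_+.$$
It follows that
$$\big|\cQ_d-\ap{q(\eta^\ell)}\big|\leq C\Delta+C\ap{\,|W_d|+|V_d^\sharp|+|j_d-\Phi\Psi(\eta^\ell)|\,}.$$
By Proposition \ref{block} and \eqref{oneblock}, $\av{\cdot}$ of the right side vanishes uniformly over $0<|d|\leq N/\log^2N$. Together with \eqref{S_close}, this completes the proof of Theorem \ref{micro}, and hence of Theorem \ref{main1}. \qed

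\end{document}
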